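# Block gluing shifts of finite type without periodic points and with arbitrary entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ we construct a block gluing $\mathbb Z^d$ shift of finite type with no periodic points. For every $d\ge6$ we prove that the entropies of block gluing $\mathbb Z^d$ shifts of finite type are exactly the nonnegative upper semicomputable reals. Noncomputable entropy and undecidable language already occur for $d=5$. All gluing gaps are constant.

## 1. Introduction

A *box* is a product of nonempty integer intervals, possibly infinite. A $\mathbb Z^d$ subshift is *block gluing with gap $g$* if any two patterns of its language, placed on finite boxes at $\ell^\infty$-distance greater than $g$, occur together in some point [BPS]. A point is *periodic* if its orbit is finite. A real is $\Pi_1$ if it is the infimum of a computable sequence of rationals. Logarithms have base 2, and SFT means nonempty shift of finite type.

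### Previous results

- Hochman and Meyerovitch [HM] proved that for $d\ge2$ the entropies of $\mathbb Z^d$ SFTs are exactly the nonnegative $\Pi_1$ reals. They also proved that strongly irreducible SFTs have computable entropy.
- Pavlov and Schraudner [PS] took up the problem of determining the entropies of block gluing SFTs. They proved that these are computable for $d=2$, and realized a large class of computable numbers for $d\ge3$. Block gluing $\mathbb Z^2$ SFTs are also known to have dense periodic points.
- Gangloff and Sablik [GS] obtained aperiodicity and all $\Pi_1$ entropies in $\mathbb Z^2$ with a gap growing linearly in the size of the blocks.
- Hochman [H] constructed strongly irreducible subshifts without periodic points. They are not of finite type.
- Salo and Törmä [ST] note in 2026 that the entropies of constant-gap block gluing SFTs are not well understood in any dimension $d\ge2$. Working in the plane, they ask whether all $\Pi_1$ entropies occur with a sublinear gap.

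To my knowledge, no block gluing SFT without periodic points, or with noncomputable entropy, was known in any dimension.

### New results

**Theorem A.** For every $d\ge4$ there is a $\mathbb Z^d$ SFT that is block gluing with gap 1 and has no periodic points.

**Theorem B.**

1. For every $d\ge6$, the entropies of block gluing $\mathbb Z^d$ SFTs are exactly the nonnegative $\Pi_1$ reals.
2. For every $\Pi_1$ real $\alpha\in(0,1)$ and every sufficiently large integer $r$, there is a block gluing $\mathbb Z^5$ SFT of entropy $r\alpha$.

All the examples of positive entropy can be chosen without periodic points.

**Corollary C.** For every $d\ge5$ there is a block gluing $\mathbb Z^d$ SFT with noncomputable entropy and undecidable language.

*Proof.* Choose a noncomputable entropy $h$ in Theorem B. Let $N_m$ count the patterns of the language on $[1,m]^d$. Repeated gluing gives
$$\frac{\log N_m}{(m+g)^d}\le h\le\frac{\log N_m}{m^d}.$$
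A decidable language would therefore make $h$ computable. ∎

A corollary in the arXiv version of [GH] asserts computability of entropy for block gluing as well as irreducible SFTs in every dimension. It relies on decidability of the language, which is proved there only under irreducibility. Corollary C shows that the block gluing clause fails. The theorems of [GH] on decidable subshifts are unaffected.

We do not settle the periodic point problem for $d=3$ or for strongly irreducible SFTs. The full entropy classification for $2\le d\le5$ and the planar question of [ST] also remain open.

### Method and credit

We write a rigid subshift on a flexible geometric carrier, so that the carrier supplies mixing while the rigid information survives. The ribbons of Pavlov [P] play a similar role. An idea from [P], used for Theorem B, is to store a real parameter in one-dimensional words, and to compare two such words by laying them across each other in a plane.

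Our carrier consists of flat *plates*, which may end only on perpendicular plates. This is also related to Schraudner's wire shift [S]. Any configuration can be cut by a new infinite plate, which gives block gluing. In high dimension, geometry alone forces plates that are large in two directions. This gives Theorem A.

For Theorem B, each plate stores a number that is at most the numbers on the plates where it ends, and large plates check an upper bound. As observed at the end of [P], slopes of balanced words can drift along chains of finite comparisons. Section 3 constructs a comparison with no drift. It uses a hierarchy in the style of Robinson [R]. The conversion of digits into a density of free bits follows [HM].

The constructions use two published results.

- There is a finite Wang tile set that tiles the plane but has no periodic tiling [B, R].
- Suppose $S\subset A^{\mathbb Z}$ is a subshift defined by a computably enumerable list of forbidden words. Then there are a finite Wang tile set and a map from tiles to $A$ such that the images of the tilings are exactly the arrays $(x,y)\mapsto a(x)$ with $a\in S$ [AS, DRS].

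## 2. Plates and the proof of Theorem A

A *scaffold* is a map $\tau:\mathbb Z^n\to\{1,\dots,n\}$ satisfying the following rules. We call $\tau(v)$ the *type* of $v$.

- **(S1)** If $\tau(v)=i$ and $j\ne i$, then $\tau(v\pm e_j)\in\{i,j\}$.
- **(S2)** For distinct $i,j,k$, no square $\{v,v+e_j,v+e_k,v+e_j+e_k\}$ has exactly three sites of type $i$.

A *plate with normal $i$* is a connected component of $\tau^{-1}(i)$ under the steps $\pm e_j$, $j\ne i$. The directions $j\ne i$ are *tangent* to it.

**Lemma 1.** Every plate $P$ is a box $P_1\times\dots\times P_n$. If $j$ is tangent to $P$, each nonempty layer $(P\pm e_j)\setminus P$ lies in a single plate $Q$, whose normal is $j$.

*Proof.* Take a maximal box $B\subset P$. If $B\ne P$, some layer $(B\pm e_j)\setminus B$ meets $P$. By (S2), membership in $P$ spreads from a site of this layer to its neighbors in the layer. The whole layer then lies in $P$, contradicting maximality.

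By (S1), a layer $(P\pm e_j)\setminus P$ has type $j$ throughout. It is connected and perpendicular to $e_j$, so it lies in one plate. ∎

In this situation we write $P\to Q$ and say that $P$ *leans on* $Q$. We call the intervals $P_k$ the *sides* of $P$. Note that
$$P\to Q\quad\Longrightarrow\quad P_k\subset Q_k\ \text{ for every } k \text{ tangent to } Q.\tag{1}$$

**Lemma 2.** Let $T$ be a set of three directions containing the normal of $P$. For every $N$ there is a finite chain $P\to\dots\to P'$, possibly of length zero, with all normals in $T$, such that $|P'_l|\ge N$ for some $l\in T$.

*Proof.* Say $T=\{1,2,3\}$ and $P$ has normal 1. Suppose that every plate reachable by such a chain has its sides in directions $1,2,3$ shorter than $N$.

Put $P^0=P$. Let $P^{m+1}$ be the plate on which $P^m$ leans in direction $+e_2$ for even $m$, and in direction $+e_1$ for odd $m$. The first coordinates of $P^0,P^2,P^4,\dots$ strictly increase. By (1), the intervals $P^m_3$ are nested and increasing. Their lengths are bounded, so they are eventually constant.

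Let $Q^m$ be the plate on which $P^m$ leans in direction $+e_3$. For large $m$, there are adjacent sites $v\in P^m$ and $v'\in P^{m+1}$ whose third coordinate is $\max P_3^m=\max P_3^{m+1}$. Then $v+e_3\in Q^m$ and $v'+e_3\in Q^{m+1}$ are adjacent sites of type 3 with the same third coordinate. Hence $Q^m=Q^{m+1}$.

This common plate is reachable, and by (1) its first side is infinite. This is a contradiction. ∎

**Corollary 3.** If $n\ge4$, then for every $N$, every scaffold has a plate with two sides of length at least $N$.

*Proof.* We may assume $N\ge2$. Lemma 2 gives a plate $P'$ with $|P'_l|\ge N$. Apply it again to $P'$, using a triple that contains the normal of $P'$ but not $l$. By (1), the side in direction $l$ does not shrink along the second chain. ∎

**Proof of Theorem A.** Fix an aperiodic Wang tile set. A configuration consists of a scaffold on $\mathbb Z^d$ and, at each site $v$, one tile for each pair $j<k$ of directions different from $\tau(v)$. Within each plate, the $(j,k)$-tiles must match horizontally along $e_j$ and vertically along $e_k$. These rules are local.

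A full hyperplane perpendicular to $e_i$, with type $i$ throughout, can be decorated legally. Stacking such hyperplanes shows that the shift is nonempty.

Given points $z,z'$ and a direction $i$, use $z$ on $\{v_i<0\}$, use $z'$ on $\{v_i>0\}$, and put a decorated hyperplane of type $i$ on $\{v_i=0\}$. Rule (S1) clearly holds. A unit square meeting the hyperplane has at least two sites of type $i$, so it cannot have three of another type. If it is perpendicular to $e_i$, it has four sites of type $i$. Thus (S2) holds. No tile rule links the hyperplane to its complement. Any two boxes at distance greater than 1 are separated by a coordinate hyperplane, so the shift is block gluing with gap 1.

A periodic point would be invariant under $p\mathbb Z^d$ for some $p\ge1$. By Corollary 3, one of its plates contains a $(p+1)\times(p+1)$ coordinate square. The tiles on opposite edges of this square coincide, which gives a periodic Wang tiling. This is impossible. ∎

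## 3. Comparing digit strings without drift

Let $D=\{0,1,2,3\}$ and $A=\{0,1\}\times D$. Words in $D^K$ are indexed from 0 and ordered lexicographically.

A *phase* is a 2-adic integer $\theta\notin\mathbb Z$. The *level* of $x\in\mathbb Z$ for this phase is the 2-adic valuation of $x-\theta$. The integers of level at least $k$ form a residue class modulo $2^k$, and those of level $k$ form a class modulo $2^{k+1}$.

### 3.1. Readings

A finite word $a\in A^I$ *spells* $w\in D^K$ *with $E$ errors* if there is a phase with the following property. For each $k<K$, all but at most $E$ positions $x\in I$ of level $k$ satisfy
$$a(x)=(k\bmod2,\ w_k).$$
Spelling passes to subintervals. Call an interval *$K$-long* if it has more than $2^{K+5}$ points.

**Lemma 4.** Let $I$ be finite and $K$-long. If $a\in A^I$ spells both $w\in D^{K+1}$ and $w'\in D^K$ with 4 errors, then $w'$ is a prefix of $w$.

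*Proof.* Let $\theta,\theta'$ be the two phases. Suppose inductively that they agree modulo $2^k$, where $k<K$. If they differ modulo $2^{k+1}$, then every position of $\theta$-level $k+1$ has $\theta'$-level $k$. There are at least 16 such positions in $I$, so one of them is an error for neither spelling. Its letter would have both parities, which is impossible.

The phases therefore agree modulo $2^{k+1}$, and their positions of level $k$ coincide. One of these is an error for neither spelling, so $w_k=w'_k$. ∎

Let $I$ be $K$-long, possibly infinite. We say that $a\in A^I$ has *$K$-reading* $w\in D^K$ if its restriction to every finite $K$-long subinterval spells, with 2 errors, some word of length $K+1$ beginning with $w$. By Lemma 4 the reading is unique when it exists. We denote it by $\operatorname{rd}_K(a)$. It is unchanged by restriction to a $K$-long subinterval.

### 3.2. Grids

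A *label* is either $*$ or a quadruple $(\pi,\sigma,\rho,e)\in\{0,1\}\times D\times D\times\{0,1\}$ such that $\sigma\le\rho$ whenever $e=0$. The *first letter* of a quadruple is $(\pi,\sigma)$, and its *second letter* is $(\pi,\rho)$.

The *initial* labels are $*$ and the quadruples with $\pi=e=0$. The *successors* of $(\pi,\sigma,\rho,e)$ are $*$ and all labels $(1-\pi,\sigma',\rho',e')$ in which $e'=1$ exactly when $e=1$ or $\sigma<\rho$. The only successor of $*$ is $*$.

A *run* is a sequence of labels that starts with an initial label and proceeds by successors. Runs of length $K$ without $*$ correspond exactly to pairs of words
$$\sigma_0\cdots\sigma_{K-1}\le\rho_0\cdots\rho_{K-1}.$$
The bit $e$ records whether a strict inequality has already occurred.

A *grid* on a rectangle $R=I\times J$ consists of the following data:

- a label and a *tag* in $\{1,3\}$ for every row and every column;
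- a designation of some rows and columns as *base*;
- two arrays $H,V:R\to(\mathbb Z/4)\cup\{\text{blank}\}$.

It must obey the rules below and their mirror images, obtained by exchanging rows with columns and $H$ with $V$.

- **(G1)** Base and non-base columns alternate. Base columns have initial labels. On a base row, $H$ is never blank and is odd exactly at the base columns.
- **(G2)** Along a row, successive non-blank values of $H$ increase by 1.
- **(G3)** Where $H$ is even, $V$ is blank.
- **(G4)** Where $H$ is odd, it equals the column's tag, and the row and column have the same label. Where $H=2$, the column's label is a successor of the row's label.
- **(G5)** In a row, between any two sites with $V=2$ there is a site where $H$ is not blank.

Any phases $\theta,\theta'$ and any infinite run $(\lambda_k)$ give a *standard grid*. Use $\theta$ for the levels of columns and $\theta'$ for those of rows. Lines of level $k$ get label $\lambda_k$, and lines of level 0 are base. On a row of level $k$, put
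$$H(x,y)=(x-\theta)/2^k\bmod4$$
if $x$ has level at least $k$, and leave $H$ blank otherwise. A column $x$ of level $k$ gets tag $(x-\theta)/2^k\bmod 4$. Define $V$ and the row tags symmetrically.

Rules (G1)–(G4) are immediate. Rule (G5) holds because between two columns of level $k-1$ lies one of level at least $k$.

For finite $I,J$, obtain $I_k,J_k$ by deleting $2^k-1$ points from each end, and put $R_k=I_k\times J_k$. For any phase,
$$I\setminus I_k\text{ and }J\setminus J_k\text{ each contain at most two points of level}\ge k.\tag{2}$$

**Lemma 5.** Consider a grid on a finite rectangle with both sides of length at least $2^{K+1}$, where $K\ge1$. There are column and row phases and a run $\lambda_0,\dots,\lambda_{K-1}$ such that, for every $k<K$:

(a) Within $R_k$, on each row of level $k$, $H$ is non-blank exactly at the columns of level at least $k$, and odd exactly at those of level $k$. The mirror statement holds for $V$.

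(b) The columns in $I_k$ and rows in $J_k$ of level $k$ have label $\lambda_k$.

*Proof.* We choose the residue classes of levels $0,1,\dots,K-1$ in turn, and then take any phases inducing them. For $k<K$, the intervals $I_k,J_k$ meet every residue class modulo $2^{k+1}$. Give the base lines level 0. Then (a) for $k=0$ is (G1).

Suppose (a) holds up to $k$, and $k+1<K$. Within $R_k$, the rows of level $k$ all have the same value of $H$ at any given column of level $k$, by the tag rule. By (G2), they have the same values of $H$ throughout $I_k$. The columns where this value is 2 are the points of $I_k$ in one class modulo $2^{k+2}$. Give this class level $k+1$, and treat rows symmetrically.

Let $y\in J_{k+1}$ have level $k+1$. At a column of $I_k$ of level at most $k$, the value of $V$ in row $y$ is even by induction. So $H$ is blank there, by the mirror of (G3).

Now let $x\in I_{k+1}$ have level at least $k+1$. The columns $x\pm2^k$ lie in $I_k$ and have level $k$, so $V(x\pm2^k,y)=2$. All columns strictly between them, other than $x$, have level less than $k$. Rule (G5) therefore forces $H(x,y)$ to be non-blank. The mirror argument applies to $V$.

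Where a row and a column of level $k+1$ cross in $R_{k+1}$, both arrays are now non-blank. By (G3) and its mirror, both are odd. Rule (G2) completes (a) for $k+1$.

By (a) and (G4), all lines of level $k$ meeting $R_k$ share one label $\lambda_k$. The label $\lambda_0$ is initial by (G1). The sites with $H=2$ show that $\lambda_{k+1}$ is a successor of $\lambda_k$. ∎

### 3.3. Comparators

Let $a\in A^I$ and $b\in A^J$, and consider a grid on $I\times J$. An *$a$-mismatch* is a site $(x,y)$ where $H$ is odd, the common label of the row and column is not $*$, and $a(x)$ differs from the first letter of that label. Define a *$b$-mismatch* likewise, using $V$, $b(y)$ and the second letter.

A *strict comparator* for $(a,b)$ is a grid with no label $*$ and no mismatch.

A *comparator* for $(a,b)$ is a grid with at most two $a$-mismatches in each row and at most two $b$-mismatches in each column, together with a horizontal or a vertical *gauge*.

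A horizontal gauge consists of maps $\gamma:I\to\{1,\dots,64\}$ and $\Gamma:I\times J\to\{0,\dots,64\}$. We require $\Gamma(x,y)=\gamma(x)$ on rows labeled $*$. Whenever both sites are in the rectangle, we also require
$$\Gamma(x,y)-\Gamma(x-1,y-1)=\begin{cases}1&\text{if row $y$ is labeled }*,\\0&\text{otherwise.}\end{cases}$$
A vertical gauge is the mirror image.

The label $*$ lets a comparison stop. The gauge makes the earliest permitted stopping level depend only on the dimensions of the rectangle, and not on the phases.

Both kinds of comparator remain valid on subrectangles. Both can be expressed by local rules over a finite alphabet, with no conditions at the boundary. Row and column data are copied along their lines, and the choice of gauge is copied everywhere. Rules (G2), (G5) and the mismatch bounds are checked along each line by finite automata with unconstrained initial states. These remember the last non-blank value, whether a 2 has been seen in the other array since then, and the mismatch count. We regard these states as part of the comparator.

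**Lemma 6.** Let $a\in A^I$ and $b\in A^J$.

(i) Suppose $I,J$ are $K$-long, $K\ge1$, and $(a,b)$ has a strict comparator. Then both $K$-readings exist and $\operatorname{rd}_K(a)\le\operatorname{rd}_K(b)$.

(ii) Suppose $I,J$ are $K$-long, $K\ge1$, both $K$-readings exist, and $(a,b)$ has a comparator. Then $\operatorname{rd}_K(a)\le\operatorname{rd}_K(b)$.

(iii) Suppose that, for every $K\ge1$ for which both $I$ and $J$ are $K$-long, both $K$-readings exist and $\operatorname{rd}_K(a)\le\operatorname{rd}_K(b)$. Then $(a,b)$ has a comparator.

*Proof.* (i) Apply Lemma 5, with $K+1$ in place of $K$, to any finite subrectangle with $K$-long sides. By (2), the restrictions of $a$ and $b$ spell the two words of the run with 2 errors. Their first $K$ digits do not depend on the subrectangle, by Lemma 4 and because any two finite subrectangles lie in a third. The run gives the inequality.

(ii) Restrict to finite $K$-long intervals. Lemma 5 gives a run $\lambda_0,\dots,\lambda_K$. Suppose its first $*$ occurs at $m<K$, so that also $\lambda_{m+1}=*$. By symmetry, assume that the gauge is horizontal.

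Choose rows $y$ and $y+2^m$ in $J_K$, of levels $m$ and $m+1$. Both are labeled $*$. The rows between them have level less than $m$ and are not labeled $*$. Following diagonals between the two rows gives
$$\gamma(x+2^m)=\gamma(x)+1\quad\text{whenever }x,\ x+2^m\in I.$$
Hence $|I|\le64\cdot2^m\le2^{K+5}$, a contradiction.

So $\lambda_0,\dots,\lambda_{K-1}$ encodes words $\sigma\le\rho$. By (2) and the mismatch bounds, $a$ and $b$ spell these words with 4 errors. By Lemma 4 they are the two readings.

(iii) The hypothesis passes to subrectangles, so by compactness we may assume that $I,J$ are finite. Let $K\ge1$ be largest such that both are $K$-long, or put $K=0$ if there is no such $K$. With $q=2^K$, one side has at most $64q$ points. By symmetry, say it is $I$.

Take the standard grid whose phases are those of the spellings of $a$ and $b$, and whose run encodes the two $K$-readings followed by $*,*,\dots$. If $K=0$, use arbitrary phases and only the label $*$. The mismatch bounds hold because the spellings have 2 errors.

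Let $x_0=\min I-1$, and let $\bar y\in\{0,\dots,q-1\}$ be the residue of $y-\theta'$ modulo $q$. Row $y$ is labeled $*$ exactly when $\bar y=0$. A horizontal gauge is given by
$$\gamma(x)=\left\lceil\frac{x-x_0}{q}\right\rceil,\qquad \Gamma(x,y)=\left\lceil\frac{x-x_0-\bar y}{q}\right\rceil.\qquad ∎$$

## 4. A block gluing SFT that enforces an upper bound

Fix $n\ge5$ and a $\Pi_1$ real $\alpha\in(0,1)$. Write $\alpha=\sum_{k\ge0}\alpha_k4^{-k-1}$, with digits not eventually 3, and put $\alpha^{(K)}=\alpha_0\cdots\alpha_{K-1}$. For $w\in D^K$,
$$w\le\alpha^{(K)}\iff\sum_{k<K}w_k4^{-k-1}\le\alpha.\tag{3}$$
Call $w$ *bad* if these inequalities fail. Since $\alpha$ is $\Pi_1$, the bad words are computably enumerable.

Fix a phase, and define $\bar a\in A^{\mathbb Z}$ by $\bar a(x)=(k\bmod2,\alpha_k)$ when $x$ has level $k$. Then $\operatorname{rd}_K(\bar a)=\alpha^{(K)}$ for every $K$.

Define $S\subset A^{\mathbb Z}$ by forbidding, for every $K\ge1$, all words of length $2^{K+5}+1$ that spell a bad word of length $K$ with 2 errors. This list is computably enumerable, and $\bar a\in S$ by Lemma 4. Take the tile set that [AS, DRS] provide for $S$, and form its product with an aperiodic tile set.

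A *verifier* for $a\in A^I$ on $I\times J$ is a valid tiling of $I\times J$ by these tiles whose image is $(x,y)\mapsto a(x)$. The word $\bar a$ has a verifier on $\mathbb Z^2$.

By compactness, a central segment of fixed length in any sufficiently large tiled square occurs in a tiling of the plane. Consequently:

**(V)** For each $K\ge1$ there is $N_K>2^{K+5}$ with the following property. If $a$ has a $K$-reading, and has a verifier on a rectangle with both sides of length at least $N_K$, then $\operatorname{rd}_K(a)\le\alpha^{(K)}$.

### Definition of $X$

A point of $X$ is a scaffold on $\mathbb Z^n$ in which every plate $P$ carries the following data.

- **(D1)** For each tangent direction $j$, a word $a^P_j\in A^{P_j}$.
- **(D2)** For each ordered pair of distinct tangent directions $j,k$, a strict comparator for $(a_j^P,a_k^P)$ and a verifier for $a_j^P$, both on $P_j\times P_k$.
- **(D3)** For each $Q$ with $P\to Q$, and each ordered pair of distinct directions $j,k$ tangent to both plates, a comparator for $(a_j^P,\ a_k^Q|_{P_k})$ on $P_j\times P_k$.

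Each item is an array indexed by one or two coordinates, and is copied along the remaining directions. The data (D1) and (D2) are written on all of $P$. The data (D3) are written only on the face of $P$ adjacent to $Q$.

The value $a_k^Q(v_k)$ can be read at the neighboring site of $Q$. Since plates are boxes, whether nearby sites belong to the same plate or face is determined locally by $\tau$. All the rules are therefore local.

A *standard hyperplane* is a full hyperplane plate on which every word is $\bar a$. Its strict comparators are standard grids with run $(k\bmod2,\alpha_k,\alpha_k,0)_{k\ge0}$, and it carries a fixed verifier for $\bar a$. It needs no data (D3). A stack of parallel standard hyperplanes lies in $X$, so $X$ is an SFT. As in Theorem A, Corollary 3 and the aperiodic tiles show that $X$ has no periodic points.

Suppose a plate $P$ has at least two $K$-long sides, where $K\ge1$. Apply Lemma 6(i) in both orders. All words $a_j^P$ with $P_j$ $K$-long then have the same $K$-reading, which we call $w_K(P)$.

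**Proposition 7.** In every point of $X$, every plate with two $K$-long sides satisfies $w_K(P)\le\alpha^{(K)}$.

*Proof.* Let $P_j,P_k$ be $K$-long. Suppose $P\to Q$ and the normal of $Q$ is neither $j$ nor $k$. By (1), the sides $Q_j,Q_k$ are $K$-long. By (D3) and Lemma 6(ii),
$$w_K(P)\le w_K(Q).\tag{4}$$

Since $n\ge5$, there is a triple of directions that contains the normal of $P$ and avoids $j,k$. Lemma 2 gives a chain from $P$ to a plate $P'$ with $|P'_l|\ge N_K$ for some $l$ in this triple. Inequality (4) holds at each step.

Now $P'_j$ and $P'_l$ are $K$-long. Choose a triple that contains the normal of $P'$ and avoids $j,l$. Lemma 2 gives a chain from $P'$ to a plate $P''$ with $|P''_{l'}|\ge N_K$ for some $l'$ in this triple. Inequality (4) again holds at each step, now using the pair $j,l$. Also $|P''_l|\ge N_K$ by (1).

Applying (V) on $P''_l\times P''_{l'}$ gives
$$w_K(P)\le w_K(P')\le w_K(P'')\le\alpha^{(K)}.\qquad ∎$$

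**Proposition 8.** Given $z,z'\in X$ and a direction $i$, some point of $X$ agrees with $z$ on $\{v_i\le-1\}$ and with $z'$ on $\{v_i\ge1\}$, except for data (D3) on $\{v_i=\pm1\}$.

*Proof.* Restrict $z,z'$ to the two half-spaces and insert a standard hyperplane $W$ at $v_i=0$. As in Theorem A, the types form a scaffold. Its plates are $W$ and the truncations of the old plates.

The data (D1) and (D2) remain valid under restriction. So do the data (D3) for every contact that does not involve $W$.

It remains to supply (D3) when the truncation of an old plate $P$ leans on $W$. For $j,k$ tangent to both, the sides $P_j,P_k$ were not truncated, and we need a comparator for $(a_j^P,\bar a|_{P_k})$. Whenever both sides are $K$-long, Proposition 7 applied in $z$ or $z'$ gives
$$\operatorname{rd}_K(a_j^P)\le\alpha^{(K)}=\operatorname{rd}_K(\bar a|_{P_k}).$$
Lemma 6(iii) provides the comparator. ∎

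For later use, fix once and for all one comparator for each pair of words that has one, and always use these choices in Proposition 8. The new data on a truncated plate then depend only on that plate and its words.

## 5. Entropy

### 5.1. Weights

For each normal direction, fix an ordered pair $(j,k)$ of tangent directions. For a site $v$ of a plate $P$, look at the strict comparator of this pair. If $H(v_j,v_k)$ is odd, let the *weight* $\omega(v)\in D$ be the digit of $a_j^P(v_j)$. Otherwise put $\omega(v)=0$. On $P$, the weight depends only on $(v_j,v_k)$.

On a standard hyperplane, $H$ is odd exactly where the row and column have the same level. The mean weight is therefore
$$\sum_{\ell\ge0}\alpha_\ell\,(2^{-\ell-1})^2=\alpha.\tag{5}$$

**Lemma 9.** In every point of $X$, for every plate $P$ and every finite rectangle $I\times J\subset P_j\times P_k$,
$$\sum_{I\times J}\omega\le\alpha|I||J|+225(|I|+|J|).$$

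*Proof.* Let $m\le m'$ be the side lengths. If $m\le64$, the sum is at most $192m'$.

Otherwise let $K\ge1$ be largest such that both sides are $K$-long, so that $m\le64\cdot2^K$. Apply Lemma 5 to the strict comparator on $I\times J$. By Lemma 4, the first word $w$ of the resulting run is $w_K(P)$. By Proposition 7 and (3), $\sum_{\ell<K}w_\ell4^{-\ell-1}\le\alpha$.

Define the *class* of a site as the minimum of its column level, its row level and $K$.

*Class $\ell<K$, inside $R_\ell$.* By Lemma 5(a) and the mirror of (G3), $H$ is odd only where both levels equal $\ell$. The weight there is $w_\ell$. These sites contribute at most
$$w_\ell\Big(\frac m{2^{\ell+1}}+1\Big)\Big(\frac{m'}{2^{\ell+1}}+1\Big)\le\frac{w_\ell\,mm'}{4^{\ell+1}}+\frac{3(m+m')}{2^\ell}.$$

*Class $\ell<K$, outside $R_\ell$.* By (2), these sites lie on at most two rows and two columns. They contribute at most
$$6\Big(\frac m{2^\ell}+1\Big)+6\Big(\frac{m'}{2^\ell}+1\Big)\le\frac{12(m+m')}{2^\ell}.$$

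*Class $K$.* There are at most $65m'$ such sites, contributing at most $195m'$.

Summing over the classes proves the bound. ∎

### 5.2. Free bits

Fix an integer $L\ge450/\alpha$. A site $v$ of a plate $P$ is *deep* if $v+te_j\in P$ for every tangent $j$ and all $|t|\le L$. This is a local property of the scaffold.

For an integer $r\ge1$, put $h=r\alpha$. Define $X_r$ by adding to each point of $X$ an arbitrary binary word of length $r\omega(v)$ at every deep site $v$. We call these the *free bits*.

The shift $X_r$ is an SFT without periodic points. It is block gluing with gap $2L+1$. Indeed, the gluing of Proposition 8 changes neither weights nor deepness on $\{|v_i|>L\}$. We keep the free bits there and choose them arbitrarily elsewhere.

A stack of standard hyperplanes and (5) show that $X_r$ has entropy at least $h$.

For the upper bound, let $B$ be a nonempty intersection of a plate with the cube $[1,N]^n$. Let $m(B)$ be its shortest tangent side length, and put
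$$s(B)=|B|/m(B)\ge1.$$
Obtain $B^\circ$ by deleting $L$ points from both ends of each tangent side. All sites of $B^\circ$ are deep, and every other deep site of $B$ is within distance $L$ of the complement of the cube. Let $F(B)=r\sum_{B^\circ}\omega$ be the number of free bits on $B^\circ$.

**Lemma 10.**

(a) $F(B)\le h|B|-h\,s(B)$.

(b) There is a constant $C$, depending on $X$ but not on $r$, such that the shape of $B$ and its $X$-symbols have a self-delimiting description of at most $C\,s(B)$ bits.

*Proof.* (a) If $m(B)\le2L$, then $F(B)=0$ and the inequality is clear. Otherwise $|B^\circ|\le|B|-2L\,s(B)$. Summing Lemma 9 over the $(j,k)$-slices of $B^\circ$ gives
$$\sum_{B^\circ}\omega\le\alpha|B^\circ|+450\,s(B)\le\alpha|B|-L\alpha\,s(B)\le\alpha|B|-\alpha\,s(B).$$
Multiply by $r$.

(b) Record the normal, the side lengths in unary, and which faces of $B$ lie in faces of its plate. Then record the arrays (D1)–(D3) restricted to $B$. There are boundedly many arrays, each indexed by at most two tangent coordinates. Since there are at least three tangent directions, a product of at most two tangent side lengths is at most $s(B)$. ∎

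We will use the following way to encode a partition of a finite cube into boxes. List the boxes in lexicographic order of their least corners. Their positions need not be recorded, because each new box starts at the least site not yet covered.

**Proof of Theorem B(2).** Take $n=5$ and any $r$ with $h=r\alpha\ge C$. Encode a pattern of $X_r$ on $[1,N]^n$ by listing its boxes $B$. For each, give the description from Lemma 10(b), followed by the $F(B)$ free bits on $B^\circ$. The description determines how many bits follow. Each box costs at most
$$C\,s(B)+h|B|-h\,s(B)\le h|B|$$
bits. The remaining free bits lie near the boundary of the cube and cost $O(N^{n-1})$.

There are thus at most $2^{hN^n+O(N^{n-1})}$ patterns, so $X_r$ has entropy exactly $h$. ∎

### 5.3. Arbitrary entropies

For small $h$, the cost of describing a plate may exceed the number of free bits it loses. We use one further coordinate, called time, to spread this cost over many slices.

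**Proof of Theorem B(1).** Every SFT entropy is $\Pi_1$ by [HM], and the one-point shift realizes 0. Let $h>0$ be $\Pi_1$, and put $n=d-1\ge5$. Choose an integer $r>h$ and construct $X_r$ for $\alpha=h/r$. Choose an integer $M\ge1$ such that
$$C+2\log u+1\le hu\qquad\text{for all }u\ge M.\tag{6}$$

A point of the $\mathbb Z^{n+1}$ shift $Y$ is a sequence $(z_t)_{t\in\mathbb Z}$ of points of $X_r$, together with marks $\mu(v,t)\in\{0,1\}$, subject to the following rules.

- **(T1)** The function $\mu(\cdot,t)$ is constant on each plate of $z_t$ and on each plate of $z_{t+1}$.
- **(T2)** If $\mu(v,t)=0$, then $z_t$ and $z_{t+1}$ have the same $X$-symbol at $v$. Their free bits may differ.
- **(T3)** If $\mu(v,t)=\mu(v,t')=1$ and $t\ne t'$, then $|t-t'|\ge M$.

These rules are local. The shift $Y$ has no periodic points, since $X_r$ has none. Taking all marks zero, the same stack of standard hyperplanes at every time, and independent free bits shows that $Y$ is nonempty and has entropy at least $h$.

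Suppose $\mu(\cdot,t)=0$ on a plate $P$ of $z_t$. By (T2), $P$ lies in a plate $P'$ of $z_{t+1}$. By (T1), the marks vanish on $P'$ too, and (T2) then gives $P'=P$. Each plate therefore persists, with all its $X$-symbols, throughout a time interval between consecutive marks. This *lifetime* may be infinite, and it has length at least $M$ by (T3). The products of plates with their lifetimes partition $\mathbb Z^{n+1}$ into boxes.

*Gluing in a spatial direction.* Glue each time slice as in $X_r$, always inserting the same standard hyperplane. Put zero marks on this hyperplane and keep all other marks. Rules (T1) and (T3) are preserved. Rule (T2) is preserved because the new comparators depend only on the truncated plate and its words, and these are constant during its lifetime.

*Gluing in time.* Keep one configuration for $t<0$ and the other for $t\ge2M+1$. Repeat slice 0 of the first at times $0,\dots,M$. Repeat slice $2M+1$ of the second at times $M+1,\dots,2M$. Put $\mu(\cdot,M)=1$, and put $\mu(\cdot,t)=0$ for the other $t\in[0,2M]$. All three rules hold. Hence $Y$ is block gluing.

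*The upper bound on entropy.* Intersect the partition into plates times lifetimes with $[1,N]^{n+1}$. This gives boxes $B\times U$. Put $u=|U|$. Encode such a box by the description from Lemma 10(b), a self-delimiting code for $u$ of at most $2\log u+1$ bits, and the $uF(B)$ free bits on $B^\circ\times U$.

If $u\ge M$, then Lemma 10(a) and (6) bound the cost by
$$(C+2\log u+1)\,s(B)+u\big(h|B|-h\,s(B)\big)\le h|B|u.$$

If $u<M$, the cost is at most $h|B|u+O(|B|)$. In this case the lifetime was truncated, so $U$ contains $1$ or $N$. The sum of $|B|$ over all such boxes is therefore at most $2N^n$.

The partition determines all marks except those at time $N$. These marks and the remaining free bits near the boundary cost $O(N^n)$. So $Y$ has at most
$$2^{hN^{n+1}+O(N^n)}$$
patterns on $[1,N]^{n+1}$, and its entropy is exactly $h$. ∎
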